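# Compact generation and K-theoretic localization for algebraic stacks with affine stabilizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the derived category of every quasi-compact, quasi-separated algebraic stack over ℚ with affine stabilizers is compactly generated by perfect complexes. The same holds for noetherian derived stacks over ℚ with affine stabilizers. This answers a question of Drinfeld and Gaitsgory. For noetherian classical stacks with affine stabilizers in any characteristic, we determine exactly when the derived category is the ind-completion of the perfect complexes. The Thomason–Trobaugh localization theorem and Nisnevich descent follow for all these stacks, with no quotient presentation, resolution property or condition on the diagonal. The main tool is a substitute for the Koszul complex on stacks that may have too few vector bundles.

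## 1. Introduction

All stacks are algebraic, quasi-compact and quasi-separated. Write $D(X)$ for the quasi-coherent derived ∞-category of $X$ and $\operatorname{Perf}(X)$ for the perfect complexes. A subscript $T$ means "acyclic outside the closed subset $T$".

Krishna and Ravi [KR] proved localization and Nisnevich descent for the K-theory of certain quotient stacks with the resolution property. Their hypotheses serve to ensure that $D_T(X)$ is compactly generated by perfect complexes. Later extensions [HK, Kh] rest on the same property.

Drinfeld and Gaitsgory [DG] showed that perfect complexes are compact on every finite type stack with affine stabilizers in characteristic zero. They left open whether perfect complexes generate.

**Previous results.** Compact generation was known in the following cases.

- Schemes [TT, BV], and quotients of quasi-projective derived schemes by linear actions in characteristic zero [BFN].
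- Stacks with quasi-finite separated diagonal, and ℚ-stacks that acquire affine diagonal and the resolution property on a representable, separated, quasi-finite flat cover [HR2].
- Stacks with affine diagonal and linearly reductive stabilizers at closed points, by local structure theorems [AHR, AHHR]. The paper [AHHR] also settles the case of affine diagonal in positive characteristic.
- Smooth stacks with affine stabilizers in characteristic zero, and more general regular stacks [DG, H].

For singular stacks with arbitrary affine stabilizers, the best general results gave the weaker property that $D(X)$ is dualizable [DG, S]. Approximation by perfect complexes was known in special cases and was known to descend along quasi-finite flat covers as above [HLLP].

**New results.** We use homological grading.

**Theorem A.** *Let $X$ have affine stabilizers, and assume one of the following.*

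- *(a) $X$ is a classical stack over ℚ.*
- *(b) $X$ is a noetherian derived stack over ℚ, with possibly unbounded structure sheaf.*
- *(c) $X$ is a noetherian classical stack whose stabilizers at points of positive characteristic are linearly reductive.*

*Let $T\subset|X|$ be closed with quasi-compact complement. Then:*

1. $D_T(X)=\operatorname{Ind}\operatorname{Perf}_T(X)$.
2. $D_T(X)_{\ge0}=\operatorname{Ind}(\operatorname{Perf}_T(X)_{\ge0})$.
3. *If $X$ is noetherian and $M\in D_T(X)$ is almost perfect (pseudo-coherent), then for every $n$ there is a map $P\to M$ with $P\in\operatorname{Perf}_T(X)$ and $n$-connective cofiber.*

The condition in (c) is necessary for $\mathcal O_X$ to be compact [HR1, Theorem C]. So a noetherian classical stack with affine stabilizers satisfies $D(X)=\operatorname{Ind}\operatorname{Perf}(X)$ **if and only if** its stabilizers in positive characteristic are linearly reductive.

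Let $\mathbb K$ denote the nonconnective K-theory of perfect complexes.

**Theorem B.** *Let $X$ be as in Theorem A, and let $U\subset X$ be a quasi-compact open substack with complement $Z$.*

1. *A perfect complex on $U$ extends to a perfect complex on $X$ if and only if its class lies in the image of $K_0(X)\to K_0(U)$.*
2. *There is a fiber sequence $\mathbb K(X\text{ on }Z)\to\mathbb K(X)\to\mathbb K(U)$.*
3. *If $Y\to X$ is representable, étale and an isomorphism over $Z_{\rm red}$, then $\mathbb K(X)\simeq\mathbb K(U)\times_{\mathbb K(Y_U)}\mathbb K(Y)$.*
4. *If $X$ is defined over a field in which $n$ is invertible, then $\mathbb K(X;\mathbb Z/n)\simeq\mathbb K(E;\mathbb Z/n)$ for every vector bundle $E\to X$.*

*Parts (2) and (3) hold for every localizing invariant.*

We also obtain the Balmer spectrum and the tensor telescope conjecture (Corollary 7.1).

**The method.** A stack with affine stabilizers is stratified by substacks $Z$ that are quasi-affine over some $B\mathrm{GL}_r$. The difficulty is to construct perfect complexes supported on a stratum. A Koszul complex requires vector bundles near $Z$, and vector bundles on $Z$ need not extend even to first order.

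For example, over $\mathbb Q[t]/(t^2)$ consider the group $\mathbb G_m\times\mathbb A^2$ with the law
$$(z,a,b)(z',a',b')=(zz'(1+tab'),\,a+a',\,b+b').$$
The central element $1+t$ is a commutator. Taking determinants shows that $\mathbb G_m$ acts trivially on every representation on a finite free module.

We replace the Koszul complex by the following object.

**Theorem C.** *Let $X$ be a noetherian derived stack over ℚ. Let $Z\subset X_{\rm cl}$ be a closed substack with a quasi-affine morphism $g_0\colon Z\to B\mathrm{GL}_r$. Then there is a derived closed immersion $i\colon W\to X$ with $W_{\rm cl}=Z$ such that:*

1. *$g_0$ extends to $W$;*
2. *$i_*\mathcal O_W$ is a perfect complex on $X$;*
3. *$i^*$ is conservative on $D_Z(X)$.*

We construct $W$ by square-zero extensions, arranged so that $\mathcal O_W$ locally has generators over $\mathcal O_X$ only in degrees $1,3,7,15,\dots$. Once the gaps exceed the cohomological dimension of $Z$, no more generators are needed. In characteristic zero, finitely many odd generators give a finite exterior algebra.

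Theorem C is the main new idea. To glue the strata we adapt three existing ideas: Thomason's $P\oplus P[1]$ trick, the descendable algebras of Mathew [M] as applied to stacks by Hall [H], and Efimov's observation that a dualizable extension of compactly generated categories is compactly generated [E]. We prove the versions that we need.

## 2. Conventions and the generation property

Derived stacks are 1-Artin stacks modelled on connective commutative ($\mathbb E_\infty$) ℚ-algebras. A ring $R$ is noetherian if $\pi_0R$ is noetherian and each $\pi_kR$ is finitely generated. All functors are derived, and $\operatorname{Hom}$ means $\pi_0$ of the mapping space. We write $D_{<0}$ for the objects with $\pi_k=0$ for all $k\ge0$.

Let $\operatorname{cd}X$ be the cohomological dimension of $X_{\rm cl}$ for quasi-coherent sheaves. It is finite for the stacks in Theorem A [HR1, Theorems 1.2 and 2.1].

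Suppose $\operatorname{cd}X\le c$. Postnikov towers converge in $D(X)$, so $\Gamma(X,-)$ lowers connectivity by at most $c$ and preserves colimits. The compact objects are then exactly the perfect complexes (see [DG, HR2]). Since $\operatorname{Hom}(P,F)=\pi_0\Gamma(P^\vee\otimes F)$, we also have:

**(2.1)** If $P$ is perfect of Tor-amplitude $\le a$ and $F$ is $s$-connective with $s>a+c$, then $\operatorname{Hom}(P,F)=0$.

We use the following form of cell attachment.

**(2.2)** Suppose $P\to M$ has $n$-connective cofiber $C$. Let $S$ be connective and let $S[n]\to C$ be surjective on $\pi_n$. Then $P'=M\times_CS[n]$ is an extension of $S[n]$ by $P$, and $P'\to M$ has $(n+1)$-connective cofiber.

**Definition.** The pair $(X,T)$ has *property (G)* if every $N\in D_T(X)$ satisfying $\operatorname{Hom}(P,N)=0$ for all $P\in\operatorname{Perf}_T(X)_{\ge0}$ lies in $D_{<0}$.

**Lemma 2.3.** *If $\operatorname{cd}X<\infty$ and $(X,T)$ has (G), then conclusions (1)–(3) of Theorem A hold.*

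*Proof.* If $N\in D_T(X)$ is right orthogonal to $\operatorname{Perf}_T(X)$, then all its shifts lie in $D_{<0}$. So $N=0$, which proves (1).

For (2), put $\mathcal P=\operatorname{Perf}_T(X)_{\ge0}$ and let $M\in D_T(X)_{\ge0}$. The category $\mathcal P_{/M}$ has finite colimits and is therefore filtered. Let $M'$ be the colimit of its tautological diagram. By compactness, $\operatorname{Hom}(P,M')=\operatorname{Hom}(P,M)$ for $P\in\mathcal P$.

The map $\operatorname{Hom}(P[-1],M')\to\operatorname{Hom}(P[-1],M)$ is injective. Indeed, a class in its kernel comes from a map $P[-1]\to P'$, with $P'\in\mathcal P_{/M}$, whose composite to $M$ is zero. The cofiber of $P[-1]\to P'$ then defines an object of $\mathcal P_{/M}$ in which the class dies.

By (G), the cofiber of $M'\to M$ lies in $D_{<0}$. It is also connective, so it is zero. This proves (2).

For (3), suppose $C\in D_T(X)_{\ge0}$ has coherent $\pi_0$. By (2), it receives a $\pi_0$-surjection from an object of $\mathcal P$. Now apply (2.2) repeatedly, starting from $0\to M$. ∎

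## 3. Proof of Theorem C

Fix $X,Z,g_0$ as in Theorem C. Put $G=\mathrm{GL}_{r,\mathbb Q}$ and $c=\operatorname{cd}Z$. This number is finite because $g_0$ is quasi-affine and $G$ is linearly reductive.

A *thickening* is a derived stack $W=\operatorname{Spec}_XB$ together with an extension $g\colon W\to BG$ of $g_0$. Here $B$ is a connective commutative algebra in $D(X)$ with coherent homotopy sheaves and $\pi_0B=\mathcal O_Z$. The cotangent complex $L_{W/X}$ is 1-connective and almost perfect [HA, §7.4.3].

All thickenings have the same field-valued points $z$. Call a perfect complex $P$ on $W$ *odd* if $\pi_k(z^*P)=0$ for all $z$ and all even $k$.

### Vector bundles on a thickening

**Lemma 3.1.** *Let $W$ be a thickening and $E\in D(W)$. The maps $g^*V\to E$, for $V$ a finite-dimensional representation of $G$, are jointly surjective on $\pi_0$.*

*Proof.* Let $Y=W\times_{BG}\operatorname{Spec}\mathbb Q$. The scheme $Y_{\rm cl}$ is quasi-affine, so it is covered by affine opens $Y_{{\rm cl},f}$ with $f\in H^0(Y_{\rm cl},\mathcal O)$.

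We claim that a power of each such $f$ lifts to $\pi_0\Gamma(Y,\mathcal O)$. Suppose a power lifts to $h\in\pi_0\Gamma(Y,\tau_{\le k-1}\mathcal O)$, where $k\ge1$. The obstruction to lifting further is
$$\partial h\in H^{k+1}(Y_{\rm cl},\pi_k\mathcal O).$$
The map $\partial$ is a derivation, because Postnikov extensions are square-zero. Its target is $f$-power torsion, because $Y_{{\rm cl},f}$ is affine. Thus $\partial(h^m)=mh^{m-1}\partial h=0$ for large $m$. The obstruction groups vanish for large $k$, and the claim follows.

Consequently $\pi_0\Gamma(Y,E)[1/f]=H^0(Y_{{\rm cl},f},\pi_0E)$. So $\pi_0\Gamma(Y,E)$ generates the sheaf $\pi_0E|_Y$.

This vector space underlies the representation $\pi_0g_*E$, which is the union of its finite-dimensional subrepresentations. Linear reductivity gives $\operatorname{Hom}(g^*V,E)=\operatorname{Hom}_G(V,\pi_0g_*E)$, and the lemma follows. ∎

**Lemma 3.2.** *Let $W$ be a thickening and $m\ge1$. There is a cofiber sequence $P\to L_{W/X}\to M$ such that:*

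- *$P$ is perfect of Tor-amplitude in $[1,m]$;*
- *$M$ is $(m+1)$-connective;*
- *the composite $g^*L_{BG}\to L_{W/X}\to M$ is null.*

*Proof.* Since $L_{BG}=\mathfrak g^\vee[-1]$, the cofiber $E$ of $g^*L_{BG}\to L_{W/X}$ is connective and almost perfect. Lemma 3.1 and (2.2) give a map $P^0\to E$ with $P^0$ perfect of Tor-amplitude in $[0,m]$ and with $(m+1)$-connective cofiber $M$.

Let $P$ be the fiber of $L_{W/X}\to M$. It is an extension of $P^0$ by $g^*L_{BG}$, so it is perfect of Tor-amplitude $\le m$. It is also an extension of $L_{W/X}$ by $M[-1]$, so it is 1-connective. ∎

### The inductive step

For $1\le a<n$, a *stage of type $(a,n)$* is a thickening $W$ with a cofiber sequence
$$P\to L_{W/X}\to M$$
such that $P$ is perfect and odd of Tor-amplitude in $[1,a]$, the complex $M$ is $n$-connective, and $g^*L_{BG}\to M$ is null. Lemma 3.2 with $m=1$ makes $Z$ a stage of type $(1,2)$.

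Given a stage, let $d\colon B\to B\oplus M$ be the algebra map classified by $L_{W/X}\to M$. Let $d_0$ be the map classified by the zero derivation. Form the square-zero extension
$$B'=B\times_{d_0,\;B\oplus M,\;d}B,\qquad W'=\operatorname{Spec}_XB'.$$
There is a fiber sequence $M[-1]\to B'\to B$. As $n\ge2$, we have $\pi_0B'=\mathcal O_Z$, and the homotopy sheaves of $B'$ are coherent.

The obstruction to extending $g$ over $W'$ is the composite $g^*L_{BG}\to M$, which is null. Choose an extension. Then $W'$ is a thickening. Put $L'=L_{W'/X}$.

**Lemma 3.3.** *There is a fiber sequence $F\to L'|_W\to P$ in which $F$ is $(2n-1)$-connective.*

*Proof.* We use the following estimate [HA, Theorem 7.4.3.1]. If a map $A\to A'$ of connective commutative algebras has $n$-connective cofiber $C$, then the map $A'\otimes_AC\to L_{A'/A}$ induced by the universal derivation has $2n$-connective fiber.

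Our derivation $B\to M$ is $B'$-linear and identifies $M$ with the cofiber of $B'\to B$. We obtain maps
$$B\otimes_{B'}M\xrightarrow{\ \varepsilon\ }L_{B/B'}\xrightarrow{\ \eta\ }M$$
whose composite is the action map. The action map has a $B'$-linear section with cofiber $M\otimes_{B'}M$, so its fiber is $2n$-connective. The fiber of $\varepsilon$ is $2n$-connective by the estimate. Hence $\operatorname{fib}(\eta)$ is $2n$-connective.

The transitivity sequence is $L'|_W\to L_{W/X}\to L_{B/B'}$, and its last two terms map compatibly to $M$. Taking fibers gives a cofiber sequence
$$L'|_W\to P\to\operatorname{fib}(\eta).$$
Take $F=\operatorname{fib}(\eta)[-1]$. ∎

**Lemma 3.4.**

1. *$W'$ can be made a stage of type $(2n-1,2n)$.*
2. *If $n>c$, then $W'$ can be made a stage of type $(a,2n-1)$ whose perfect complex $P'$ satisfies $P'|_W\simeq P$.*

*Proof.* (1) Apply Lemma 3.2 to $W'$ with $m=2n-1$, obtaining $P'\to L'\to M'$. For $k\le2n-2$, the connectivity of $M'$ and Lemma 3.3 give
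$$\pi_k(z^*P')\cong\pi_k(z^*L')\cong\pi_k(z^*P).$$
For $k\ge2n$ we have $\pi_k(z^*P')=0$. The remaining degree $2n-1$ is odd, so $P'$ is odd.

(2) We have $2n-1>a+c$. By (2.1), the sequence of Lemma 3.3 splits. Write $E=L'|_W=P\oplus F$.

We lift the inclusion $P\to E$ by Milnor patching [SAG, Theorem 16.2.0.2 and Proposition 16.2.3.1]. Patching identifies connective $B'$-modules with triples $(E_0,E_1,\varphi)$, where the $E_i$ are connective $B$-modules and $\varphi\colon d_0^*E_0\simeq d^*E_1$. Perfectness and Tor-amplitude can be tested on the $E_i$. These statements pass from rings to our setting by smooth descent.

Let $\rho\colon B\oplus M\to B$ be the projection. Using $\rho^*\varphi$ to identify the two modules, write the triple of $L'$ as $(E,E,\varphi)$ with $\rho^*\varphi=\mathrm{id}$. The composite
$$d_0^*P\to d_0^*E\xrightarrow{\ \varphi\ }d^*E\to d^*F$$
is null. This follows from (2.1) on $\operatorname{Spec}_X(B\oplus M)$, whose classical truncation is $Z$.

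So $d_0^*P\to d^*E$ factors through a map $\psi\colon d_0^*P\to d^*P$. Since $P\to E$ is split injective, $\rho^*\psi\simeq\mathrm{id}$. Since $\rho$ is an isomorphism on $\pi_0$, the functor $\rho^*$ is conservative on connective modules. Thus $\psi$ is an equivalence.

The triple $(P,P,\psi)$ defines a perfect complex $P'$ on $W'$ with a map $P'\to L'$ lifting $P\to E$. The complex $P'$ is odd of Tor-amplitude in $[1,a]$.

Its cofiber $M'$ is connective and restricts to $F$. Restriction to $W$ preserves the lowest nonzero homotopy sheaf, so $M'$ is $(2n-1)$-connective. Finally, $g^*L_{BG}\to M'$ is null by (2.1). ∎

### The limit

Start with $W_0=Z$, of type $(1,2)$. Apply Lemma 3.4(1) until $n>c$, and then apply Lemma 3.4(2) forever. We obtain stages $W_j=\operatorname{Spec}_XB_j$ of types $(a_j,n_j)$, with sequences $P_j\to L_{W_j/X}\to M_j$. They satisfy
$$a_j\le2^{j+1}-1,\qquad n_j\to\infty,\qquad P_{j+1}|_{W_j}\simeq P_j\ \text{ for }j\ge j_0,$$
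for some $j_0$.

Put $B=\lim B_j$ and $W=\operatorname{Spec}_XB$. The fiber of $B_{j+1}\to B_j$ is $(n_j-1)$-connective, so each truncation of the tower is eventually constant. Hence the limit commutes with smooth pullback and has coherent homotopy sheaves. A compatible system of vector bundles on the truncations of $W$ defines a vector bundle on $W$. Thus $g$ extends to $W$, which proves Theorem C(1).

*Proof of Theorem C(2).* The connectivities of $L_{B_j/B}$ and $M_j$ tend to infinity. So for every $z$ and $k$,
$$\pi_k(z^*L_{W/X})\cong\pi_k(z^*P_{j_0}).$$
These graded vector spaces lie in odd degrees $\le a_{j_0}$. Their total dimension is bounded by some $e$ independent of $z$.

Work on a smooth affine chart $\operatorname{Spec}R\to X$. Let $\kappa$ be a residue field of $\pi_0R$ at a point of $Z$. Then $B\otimes_R\kappa$ is a connective commutative $\kappa$-algebra with $\pi_0=\kappa$.

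In characteristic zero, such an algebra has a minimal model $(\operatorname{Sym}_\kappa V,\partial)$. Here $V$ is in positive degrees, $\partial$ is decomposable, and $V$ is the homotopy of the cotangent complex at the augmentation. In our case $V=\pi_*(z^*L_{W/X})$. So $\operatorname{Sym}_\kappa V$ is an exterior algebra concentrated in degrees $\le ea_{j_0}$.

At points outside $Z$ the fiber of $B$ is zero. Thus the almost perfect $R$-module $B$ has uniformly bounded fibers. Minimal resolutions over the local rings of $\pi_0R$ show that $B\otimes_R\pi_0R$ has finite Tor-amplitude. Therefore so does $B$, and $B$ is perfect [HA, Proposition 7.2.4.23]. ∎

*Proof of Theorem C(3).* Work again on a smooth affine chart $\operatorname{Spec}R$. Let $A$ be the Koszul algebra over $R$ on generators $f_1,\dots,f_s$ of the ideal of $Z$. Choose generators $y_1,\dots,y_m$ of $\pi_1A$. They define a map $\Lambda=\operatorname{Sym}_{\mathbb Q}(\mathbb Q^m[1])\to A$. Put
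$$C=A\otimes_\Lambda\mathbb Q.$$
This attaches 2-cells killing the $y_i$. So $\pi_0C=B_0$ and $\pi_1C=0$.

Tensoring with $C$ is conservative on $D_Z(R)$. Indeed, the exterior algebra $\Lambda$ has a finite filtration whose quotients are shifts of ℚ. Hence $C\otimes_RN=0$ implies $A\otimes_RN=0$. The $f_i$ act locally nilpotently on the homotopy of any object of $D_Z(R)$, so removing one Koszul factor at a time gives $N=0$.

It now suffices to construct an $R$-algebra map $B\to C$. Put $C_j=\tau_{<2^{j+1}}C$. We construct compatible maps $B_j\to C_j$, starting with $B_0=C_0$.

Let $n=2^{j+1}$. The fiber $I$ of $C_{j+1}\to C_j$ lies in degrees $[n,2n-1]$. Such a map is a square-zero extension [HA, §7.4.1], classified by a map $L_{C_j/R}\to I[1]$. Composing with $B_j\to C_j$ gives a derivation $L_{B_j/R}\to I[1]$.

Its restriction to $P_j$ is null: we are on an affine, $P_j$ has Tor-amplitude $\le n-1$, and $I[1]$ is $(n+1)$-connective. So the derivation factors through $M_j$. This factorization gives a map of square-zero extensions $B_{j+1}\to C_{j+1}$ over $B_j\to C_j$. Passing to the limit gives $B\to C$. ∎

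## 4. Generation along a stratum

**Proposition 4.1.** *Let $Z\subset|X|$ be closed. Suppose that $K\in D(X)$ is a connective commutative algebra such that:*

- *(K1) $K\in\operatorname{Perf}_Z(X)$;*
- *(K2) $K\otimes-$ is conservative on $D_Z(X)$;*
- *(K3) for every $K$-module $E$, the maps to $E$ from finite locally free $K$-modules are jointly surjective on $\pi_0$.*

*Then $(X,Z)$ has (G).*

*Proof.* Let $N\in D_Z(X)$ satisfy the hypothesis of (G). A finite locally free $K$-module $V$ belongs to $\operatorname{Perf}_Z(X)_{\ge0}$. So for $k\ge0$,
$$\operatorname{Hom}_K(V[k],K^\vee\otimes N)=\operatorname{Hom}(V[k],N)=0.$$
By (K3), $K^\vee\otimes N\in D_{<0}$.

In our applications $\mathcal O_X\to K$ is surjective on $\pi_0$, and we include this in (K1). Then $J=\operatorname{fib}(\mathcal O_X\to K)$ is connective and perfect, so $J^\vee\otimes-$ preserves $D_{<0}$.

Let $K_n=\operatorname{cofib}(J^{\otimes n}\to\mathcal O_X)$. It is an iterated extension of the complexes $J^{\otimes k}\otimes K$ with $0\le k<n$. Hence $K_n^\vee\otimes N\in D_{<0}$. There is a fiber sequence
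$$\operatorname{colim}_nK_n^\vee\otimes N\to N\to N':=\operatorname{colim}_n(J^\vee)^{\otimes n}\otimes N.$$
The map $K\otimes J\to K$ is null as a map of $K$-modules. Its $K$-linear dual is therefore null, and so $K\otimes N'=0$. By (K2), $N'=0$. Thus $N\in D_{<0}$. ∎

**Corollary 4.2.** *Let $X$ be noetherian, and either classical or derived over ℚ. Let $Z\subset X_{\rm cl}$ be a closed substack that is quasi-affine over $B\mathrm{GL}_r$. Then $(X,Z)$ has (G) in each of the following cases:*

1. *$Z$ is a ℚ-stack;*
2. *$X$ is classical and $\operatorname{cd}Z=0$.*

*Proof.* We use flat excision [TT, Theorem 2.6.3]: a flat map of noetherian rings that is an isomorphism modulo $I$ identifies the complexes supported on $V(I)$, and also the perfect ones.

(1) If $X$ is classical, excision lets us replace $X$ by $X_{\mathbb Q}$. Now take $K=i_*\mathcal O_W$ from Theorem C. Conditions (K1) and (K2) are part of that theorem, and (K3) is Lemma 3.1.

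(2) Here an ordinary Koszul algebra on the formal completion suffices. Let $I$ be the ideal of $Z$ and $X_n=V(I^{n+1})$. The stack $Z$ has the resolution property [Th; HR2, §7]. Since $\operatorname{cd}Z=0$, every vector bundle $V$ on $Z$ lifts to a compatible system $\widehat V=(V_n)$ on the $X_n$. Likewise, a surjection $V'\to I/I^2$ from a vector bundle lifts to compatible surjections $V'_n\to I/I^{n+2}$.

On a smooth affine chart $\operatorname{Spec}R$, these data give a surjection $\widehat V'_R\to I\widehat R$ from a finite projective module over the $I$-adic completion $\widehat R$. Let $K_R$ be its Koszul algebra. It is perfect over $\widehat R$ and supported on $V(I)$, so it is perfect over $R$.

For a map of charts $R\to R'$, the map $\widehat R\otimes_RR'\to\widehat{R'}$ is an equivalence after derived $I$-completion. Hence $K_R\otimes_RR'\simeq K_{R'}$. So the $K_R$ define an algebra $K$ with $\pi_0K=\mathcal O_Z$ satisfying (K1). It satisfies (K2) because it is locally a Koszul complex on elements of $I\widehat R$.

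Each $\widehat V$ defines in the same way a locally free $K$-module $V_K$ with $\pi_0V_K=V$. Since $\operatorname{cd}Z=0$, we have $\operatorname{Hom}_K(V_K,E)=\operatorname{Hom}_Z(V,\pi_0E)$. The resolution property gives (K3). ∎

## 5. Gluing

In this section $X$ is noetherian, either classical or derived over ℚ, with $\operatorname{cd}X\le c<\infty$. Let $j\colon U\to X$ be an open immersion with complement $Z$. Put $\Gamma_ZM=\operatorname{fib}(M\to j_*j^*M)$.

Choose a smooth surjection $p\colon\operatorname{Spec}A\to X$. Put $\mathcal A=p_*\mathcal O$ and $\mathcal J=\operatorname{fib}(\mathcal O_X\to\mathcal A)$.

**Lemma 5.1.** *The map $\mathcal J^{\otimes n}\to\mathcal O_X$ is null for $n=c+3$.*

*Proof.* Let $E$ be the restriction of $(\mathcal J[1])^{\otimes n}$ to $X_{\rm cl}$, and let $A_0=\pi_0A$.

By base change, the pullback of $\mathcal A$ to $\operatorname{Spec}A_0$ is $\Gamma(Y,\mathcal O)$ for a quasi-separated algebraic space $Y$ that is faithfully flat and of finite type over $A_0$. This is a bounded complex with countably generated homology. For an $A_0$-module $N$, the complex $\Gamma(Y,\mathcal O)\otimes N=\Gamma(Y,N_Y)$ lies in degrees $\le0$, and $N$ injects into its $\pi_0$. It follows that $E$ is bounded, has countably generated homotopy sheaves, and has Tor-amplitude $\le0$.

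We claim that
$$\operatorname{Ext}^k(E,N)=0\quad\text{for all }k>c+1\text{ and all quasi-coherent sheaves }N.\tag{$*$}$$

First, $E$ is a sequential colimit of uniformly bounded complexes $F_m$ with coherent homotopy. For a sheaf, this holds because it is a countable union of coherent subsheaves. In general, induct on the length of $E$. Maps out of bounded coherent complexes commute with uniformly bounded filtered colimits, so each Postnikov connecting map is represented by a map of sequences after reindexing.

Next, the tower $\mathcal Ext^t(F_m,N)$ is pro-zero for $t>0$. This can be checked over $A_0$. For an injective $A_0$-module $I$,
$$\operatorname{colim}_m\operatorname{Hom}(\operatorname{Ext}^t_{A_0}(F_m,N),I)=\pi_t\bigl(E\otimes\operatorname{Hom}(N,I)\bigr)=0.$$
Apply this to an embedding of the $m$-th term in an injective module. It shows that some transition map to that term is zero.

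The spectral sequence $H^s(X_{\rm cl},\mathcal Ext^t(F_m,N))\Rightarrow\operatorname{Ext}^{s+t}(F_m,N)$ has $0\le s\le c$. So $\operatorname{Ext}^k(F_m,N)$ is pro-zero for $k>c$. The Milnor sequence gives $(*)$.

Finally,
$$\pi_i\operatorname{Map}(\mathcal J^{\otimes n},\pi_k\mathcal O_X[k])=\operatorname{Ext}^{n+k-i}(E,\pi_k\mathcal O_X),$$
which vanishes for $i=0,1$ and $k\ge0$. The Postnikov tower of $\mathcal O_X$ now gives $\operatorname{Hom}(\mathcal J^{\otimes n},\mathcal O_X)=0$. ∎

Call a map $F\to M$ in $D(X)$ *compact* if, for every map from $M$ to a filtered colimit $\operatorname{colim}N_\lambda$, the composite from $F$ factors through some $N_\lambda$. Composing a compact map with any map, on either side, gives a compact map.

**Lemma 5.2.** *If $M\in D(X)$ and $j^*M$ is perfect, there is a compact map $F\to M$ that is an equivalence on $U$.*

*Proof.* The functor $p_*$ preserves colimits and satisfies the projection formula. It is conservative because the source of $p$ is affine. By Barr–Beck, $\operatorname{Mod}_{\mathcal A}(D(X))\simeq D(A)$. In particular, $\Gamma(X,-)$ is conservative on $\mathcal A$-modules.

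Take $n$ as in Lemma 5.1, and let $S$ range over the nonempty subsets of $\{1,\dots,n\}$. Let $\mathcal C$ be the category of diagrams $(N_S)$ in $D(X)$ that are modules over the diagram of algebras $(\mathcal A^{\otimes S})$. The functors $N\mapsto\Gamma(X,N_S)$ preserve limits and colimits and are jointly conservative. So $\mathcal C$ is compactly generated.

Define colimit-preserving functors $\alpha\colon D(X)\to\mathcal C$ and $\beta\colon\mathcal C\to D(X)$ by
$$\alpha(M)=(\mathcal A^{\otimes S}\otimes M)_S,\qquad\beta(N)=\lim_SN_S.$$
Then $\beta\alpha(M)=\operatorname{cofib}(\mathcal J^{\otimes n}\to\mathcal O_X)\otimes M$. By Lemma 5.1, the natural map $\mathrm{id}\to\beta\alpha$ has a retraction $r$.

Write $\alpha(M)$ as a filtered colimit of compact objects $C_i$. Each composite
$$\beta(C_i)\to\beta\alpha(M)\xrightarrow{\ r\ }M$$
is compact. Indeed, given $M\to\operatorname{colim}N_\lambda$, the map $C_i\to\operatorname{colim}\alpha(N_\lambda)$ factors through one term. Now apply $\beta$ and $r$.

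The object $j^*M$ is compact in $D(U)$ and is a retract of $\operatorname{colim}j^*\beta(C_i)$. So $j^*\beta(C_i)\to j^*M$ has a section for some $i$. Using that section, put
$$F=\beta(C_i)\times_{j_*j^*\beta(C_i)}j_*j^*M.$$
The composite $F\to\beta(C_i)\to M$ is compact and is an equivalence on $U$. ∎

**Lemma 5.3.** *Suppose $D_Z(X)=\operatorname{Ind}\operatorname{Perf}_Z(X)$. For every $P\in\operatorname{Perf}(U)$, the complex $P\oplus P[1]$ extends to a perfect complex on $X$.*

*Proof.* By Lemma 5.2 there are compact maps
$$F\xrightarrow{\ u\ }F'\xrightarrow{\ u'\ }j_*P$$
that are equivalences on $U$. The fiber of $u'u$ is a filtered colimit of objects $S_i\in\operatorname{Perf}_Z(X)$. Put $F_i=\operatorname{cofib}(S_i\to F)$, so that $\operatorname{colim}F_i=j_*P$.

Since $u'$ is compact, it factors through a map $v\colon F'\to F_i$ for some $i$. Let $q\colon F\to F_i$ be the canonical map, and put $e=vu$. Then $e$ is compact. The maps $q$ and $e$ agree after composition with $F_i\to j_*P$, which is an equivalence on $U$. Hence
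$$Q=\operatorname{cofib}(q-e\colon F\to F_i)$$
restricts to $P\oplus P[1]$.

It remains to show that $Q$ is compact. For a family $(N_\lambda)$, put
$$\delta(M)=\operatorname{coker}\Bigl(\bigoplus\operatorname{Hom}(M,N_\lambda)\to\operatorname{Hom}\bigl(M,\bigoplus N_\lambda\bigr)\Bigr).$$
The displayed map is always injective, so $\delta$ is a cohomological functor. It inverts all shifts of $q$, because $S_i$ is compact. It kills all shifts of $e$, because $e$ is compact. Therefore it inverts all shifts of $q-e$, and $\delta(Q)=0$. So $Q$ is compact, hence perfect. ∎

**Proposition 5.4.** *Let $T\supset Z$ be closed. If $(X,Z)$ and $(U,T\cap U)$ have (G), then so does $(X,T)$.*

*Proof.* Let $N\in D_T(X)$ satisfy the hypothesis of (G). Property (G) for $Z$ gives $\Gamma_ZN\in D_{<0}$. Since $j_*$ preserves $D_{<0}$, it suffices to show that $j^*N\in D_{<0}$. So let $P\in\operatorname{Perf}_{T\cap U}(U)_{\ge0}$ and $\varphi\colon P\to j^*N$. We must show that $\varphi=0$.

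By Lemmas 2.3 and 5.3, $P\oplus P[1]$ extends to a perfect complex $Q$, which is supported on $T$. The map $(\varphi,0)$ gives $Q\to j_*j^*N$. Its composite to $\Gamma_ZN[1]$ factors through some $S\in\operatorname{Perf}_Z(X)$. Replacing $Q$ by $\operatorname{fib}(Q\to S)$, we obtain a map $Q\to N$ extending $(\varphi,0)$.

The complex $\tau_{<0}Q$ is almost perfect and supported on $Z$. By Lemma 2.3, there is a map $S'\to\tau_{<0}Q$ with $S'\in\operatorname{Perf}_Z(X)$ whose cofiber is as highly connective as we like. Choose that connectivity to be at least 2, and large enough that (2.1) lifts $Q\to\tau_{<0}Q$ to $S'$.

Then $Q\to S'$ is an isomorphism on $\pi_k$ for $k<0$, and $\pi_0S'=0$. Its fiber $Q'$ is therefore connective. It is also perfect, supported on $T$, and equal to $Q$ on $U$. By hypothesis $Q'\to N$ is zero. Restricting to $U$ gives $\varphi=0$. ∎

## 6. Proof of Theorem A

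By Lemma 2.3, it suffices to prove (G).

**Cases (b) and (c).** We use noetherian induction on $T$, the empty case being trivial. Give a nonempty $T$ its reduced classical structure. By generic flatness and [HR1, Proposition 2.6], it has a nonempty open substack $T^\circ$ that is quasi-affine over some $B\mathrm{GL}_r$ and is a gerbe over an integral affine scheme $S$.

We claim that, after shrinking $S$, either $T^\circ$ is a ℚ-stack or $\operatorname{cd}T^\circ=0$. Only case (c) needs an argument.

Following [HR1], call an affine algebraic group *nice* if its identity component is of multiplicative type and its number of geometric components is invertible in the field. In positive characteristic, nice is equivalent to linearly reductive. In a family, the locus of nice fibers is constructible [HR1, Theorem 1.2 and Lemma 2.3].

If the generic stabilizer is not nice, shrink $S$ so that no stabilizer is nice. Then $T^\circ$ has no points of positive characteristic, so it is a ℚ-stack.

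If the generic stabilizer is nice, spread out from a finite extension of the function field. After shrinking $S$, there is a finite faithfully flat $S'\to S$ with $T^\circ_{S'}=BH$. Here $H$ is an extension of a constant finite group of invertible order by a diagonalizable group. Flat base change gives $\operatorname{cd}T^\circ=0$. This proves the claim.

Put $Z=T\setminus T^\circ$ and $U=X\setminus Z$. Then $T^\circ$ is closed in $U$, and $(U,T^\circ)$ has (G) by Corollary 4.2. The pair $(X,Z)$ has (G) by induction. Proposition 5.4 gives (G) for $(X,T)$.

**Case (a).** By [R, Corollary C], $X$ is a limit of stacks of finite presentation over ℚ along affine transition maps. These stacks eventually have affine stabilizers [HR1, Theorem 2.8], and the quasi-compact open $X\setminus T$ descends. So there is an affine map $f\colon X\to X_0$, with $X_0$ as in case (b), such that $T=f^{-1}(T_0)$ for a closed subset $T_0$.

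If $N$ satisfies the hypothesis of (G) for $(X,T)$, then by adjunction $f_*N$ satisfies it for $(X_0,T_0)$. Thus $f_*N\in D_{<0}$. Since $f_*$ is t-exact and conservative, $N\in D_{<0}$. ∎

## 7. Applications

*Proof of Theorem B.* The sequence $D_Z(X)\to D(X)\to D(U)$ is a localization sequence. By Theorem A, all three categories are compactly generated, and their compact objects are the perfect complexes in them.

The Thomason–Neeman localization theorem [N] now shows that
$$\operatorname{Perf}(X)/\operatorname{Perf}_Z(X)\to\operatorname{Perf}(U)$$
is fully faithful and that every object of the target is a summand of an object in the image. It also gives the criterion in (1). Applying a localizing invariant gives (2).

In (3), the stack $Y$ also satisfies the hypotheses of Theorem A. Pullback is an equivalence $\operatorname{Perf}_Z(X)\simeq\operatorname{Perf}_Z(Y)$. Indeed, this assertion is smooth-local on $X$, so it reduces to étale excision for algebraic spaces. Comparing the localization sequences of $X$ and $Y$ gives (3).

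For (4), the projection $X\times\mathbb A^1\to X$ is affine. By Theorem A, pullbacks of perfect complexes therefore generate $D(X\times\mathbb A^1)$. So $\operatorname{Perf}(X\times\mathbb A^1)$ is Morita equivalent to $\operatorname{Perf}(X)[t]$.

For any small dg category $\mathcal C$ over a field in which $n$ is invertible, $\mathbb K(\mathcal C;\mathbb Z/n)\simeq\mathbb K(\mathcal C[t];\mathbb Z/n)$ [Ta]. Hence $\mathbb K(-;\mathbb Z/n)$ is $\mathbb A^1$-invariant on our stacks. As in [KR], scalar multiplication is an $\mathbb A^1$-homotopy from the identity of $E$ to the projection onto the zero section. This proves (4). ∎

**Corollary 7.1.** *Let $X$ be as in case (a) or (c) of Theorem A.*

1. *Every closed subset with quasi-compact complement is the support of a perfect complex.*
2. *The Balmer spectrum of $\operatorname{Perf}(X)$ is homeomorphic to $|X|$.*
3. *If $X$ is noetherian, every smashing tensor ideal of $D(X)$ is generated by perfect complexes.*

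*Proof.* If $X$ is noetherian, apply Theorem A(3) to $\mathcal O_{T_{\rm red}}$ with $n=2$. This gives $P\in\operatorname{Perf}_T(X)_{\ge0}$ with $\pi_0P=\mathcal O_{T_{\rm red}}$, so its support is $T$. In case (a), pull back such a complex from the approximation $X_0$ of §6. This proves (1).

Compact generation together with (1) is the *Thomason condition* of Hall and Rydh. They prove (2) for stacks of finite cohomological dimension satisfying that condition, and (3) for noetherian stacks satisfying it [HR3]. ∎
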